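\documentclass[10pt,twoside]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{prop}[thm]{{\sc Proposition}}
\newtheorem{lem}[thm]{{\sc Lemma}}
\newtheorem{cor}[thm]{{\sc Corollary}}
\newtheorem{claim}[thm]{{\sc Claim}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{{\sc Remark}}

\newcommand{\irr}{\operatorname{irr}}
\newcommand{\fibgon}{\operatorname{fibgon}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}

\title[On the degree of irrationality]{On the degree of irrationality of
irreducible symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

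\begin{abstract}
Fix a deformation class of irreducible symplectic manifolds of dimension at
least four with $b_2\ge 5$. We decide whether the degree of irrationality of a
very general polarized member tends to infinity with the degree of the
polarization. It does if and only if no automorphism acting trivially on $H^2$
has a fixed component of codimension two. Among the known deformation classes,
the exceptions are the generalized Kummer fourfolds and sixfolds.
\end{abstract}

\maketitle

\section{Introduction}

The {\em degree of irrationality\/} $\irr(X)$ of a complex projective variety
$X$ is the least degree of a dominant rational map
$X\dashrightarrow\PP^{\dim X}$. It is an upper bound for two related
invariants:
\begin{enumerate}
\item the {\em fibering gonality\/} $\fibgon(X)$, which is the least gonality
of the general fibre of a rational fibration of $X$ by curves;
\item the least degree $u(X)$ of a generically finite dominant rational map
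from $X$ to a uniruled variety.
\end{enumerate}
Bastianelli, De Poi, Ein, Lazarsfeld and Ullery conjectured that the degree of
irrationality of a very general polarized $K3$ surface is unbounded as the
degree of the polarization grows \cite[Conjecture 4.2]{BDELU}. For abelian
surfaces the opposite happens: Chen proved that a very general one has
$\irr\le4$, whatever the polarization \cite{Chen}. See \cite{CM} for a survey.

We answer the same question for irreducible symplectic manifolds of higher
dimension. These are the simply connected compact K\"ahler manifolds $X$ for
which $H^0(X,\Omega^2_X)$ is spanned by a symplectic form. We write $q$ for the
Beauville--Bogomolov--Fujiki form. A {\em polarization\/} is a primitive ample
class. The three invariants above are constant on the very general members of
an irreducible algebraic family, since these members are isomorphic as abstract
schemes. The answer depends on the group
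$$
\Gamma(X):=\ker\bigl(\operatorname{Aut}(X)\to O(H^2(X,\ZZ))\bigr),
$$
whose basic properties are due to Huybrechts \cite[Proposition 9.1]{Huy} and to
Hassett and Tschinkel \cite[Theorem 2.1]{HT}.

\begin{thm}\label{gamma}
Let $X$ be an irreducible symplectic manifold. The group $\Gamma(X)$ is finite.
It acts fibrewise on the Kuranishi family of $X$, and this action identifies it
with $\Gamma(X_t)$ for each fibre $X_t$.
\end{thm}

The fixed components of elements of $\Gamma(X)$ are symplectic, so their
codimensions are even. These codimensions are deformation invariants. We call
$\Gamma(X)$ {\em free in codimension two\/} if none of them equals two. Our
main result reads as follows.

\begin{thm}\label{main}
Let $X$ be an irreducible symplectic manifold of dimension $2n\ge4$ with
$b_2(X)\ge5$. Consider sequences $(X_j,h_j)$ of very general polarized
manifolds such that $X_j$ is deformation equivalent to $X$ and
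$q(h_j)\to\infty$.
\begin{enumerate}
\item If $\Gamma(X)$ is free in codimension two, then $\irr(X_j)$,
$\fibgon(X_j)$ and $u(X_j)$ tend to infinity along every such sequence.
\item Otherwise there is such a sequence along which all three are bounded.
\end{enumerate}
\end{thm}

\begin{cor}\label{known}
The degree of irrationality of a very general polarized manifold tends to
infinity with the degree of the polarization for the deformation types
$$
K3^{[n]}\ (n\ge2),\qquad \mathrm{Kum}^n\ (n\ge4),\qquad \mathrm{OG}6,\qquad
\mathrm{OG}10 .
$$
It does not for the types $\mathrm{Kum}^2$ and $\mathrm{Kum}^3$. Moreover, a
single constant bounds the degree of irrationality of all projective manifolds
of type $\mathrm{Kum}^3$.
\end{cor}

\begin{remark}
Voisin \cite{Voi} and Bai \cite{Bai} gave lower bounds for measures of
irrationality of irreducible symplectic manifolds. Their bounds depend on the
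dimension and on the second cohomology, and do not grow with the polarization.
Gounelas and Ottem observed that Hilbert squares of $K3$ surfaces, which have
Picard number at least two, have bounded degree of irrationality for infinitely
many degrees \cite[\S1.2]{CM}. Theorem \ref{main} gives no rate of growth, and
its proof does not apply to $K3$ surfaces.
\end{remark}

\begin{remark}
The main step, Proposition \ref{gonal}, is an inequality of the kind predicted
by Vojta's conjectures. It rests on Demailly's existence theorem \cite{Dem11}
for the jet differentials of Green and Griffiths, and on Verbitsky's theory of
trianalytic subvarieties. The relation between the Atiyah class and formal
Hamiltonian vector fields comes from Kapranov \cite{Kap}. K\"ahler classes on
blow-ups of very general deformations were exploited by Entov and Verbitsky
\cite{EV}, and equidistribution of divisors in the period domain by Amerik and
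Verbitsky \cite{AV}. Proposition \ref{genus} adapts an argument of Ein and
Lazarsfeld for $K3$ surfaces \cite{EL}. The idea of passing to a quotient in
Theorem \ref{main} (2) is Chen's \cite{Chen}.
\end{remark}

\section{Proof of Theorem}

Let $\mathcal X\to B$ be the Kuranishi family of $X$ over a small ball. Put
$\Gamma=\Gamma(X)$ and identify each $H^2(X_t,\ZZ)$ with a fixed lattice
$\Lambda$. Let $\cK\subset B\times\Lambda_\RR$ be the set of pairs
$(t,\omega)$ such that $\omega$ is a K\"ahler class on $X_t$.

We use two standard facts on a smooth family of compact K\"ahler manifolds. A
limit of pseudoeffective classes is pseudoeffective. If real $(1,1)$-classes on
fibres converge to a K\"ahler class, then almost all of them are represented by
K\"ahler forms, and these forms can be chosen to converge smoothly. With the
local Torelli theorem, the second fact gives:
\begin{equation}\label{approx}
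\begin{minipage}{0.85\textwidth}
if $(o,\omega)\in\cK$ and $\omega_j\to\omega$ in $\Lambda_\RR$, then there are
$t_j\to o$ with $(t_j,\omega_j)\in\cK$ for large $j$.
\end{minipage}
\end{equation}

The proof uses three Propositions. The first two bound the genus of a curve
from above and from below. The third produces maps of bounded degree.

\begin{prop}\label{gonal}
Assume that $\Gamma$ is free in codimension two. For almost every $o\in B$ the
following holds. Given a K\"ahler class $\omega$ on $X_o$, an integer $d$ and
$\varepsilon>0$, there is a neighbourhood $U$ of $(o,\omega)$ in $\cK$ with
this property. For each $(t,\omega')\in U$ there is a proper analytic subset
$A\subset X_t$ such that
$$
2g(C)-2\le\varepsilon\deg f^*\omega'
$$
whenever $C$ is a smooth projective curve of gonality at most $d$, the map
$f:C\to X_t$ is birational onto its image, and $f(C)\not\subset A$.
\end{prop}

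\begin{proof}
We first fix some notation. For $r\ge1$ the group
$G_r=\Gamma^r\rtimes\mathfrak S_r$ acts symplectically on $X_t^r$. Since
$2n\ge4$ and $\Gamma$ is free in codimension two, each nontrivial element has
fixed locus of codimension at least four. Its age at a fixed point is half the
codimension. By the Reid--Tai criterion, $V_t=X_t^r/G_r$ has terminal
singularities. Its canonical bundle is trivial, and its singular locus is the
image of the points with nontrivial stabilizer.

The family of the $V_t$ is locally trivial. Hence functorial resolution gives a
smooth family of projective morphisms $M_t\to V_t$ which are isomorphisms over
the smooth locus. As $V_t$ is $\QQ$-factorial and terminal,
\begin{equation}\label{terminal}
\begin{minipage}{0.85\textwidth}
$K_{M_t}$ is an effective integral divisor whose support is the whole preimage
of $\operatorname{Sing}V_t$.
\end{minipage}
\end{equation}
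For $\omega\in\Lambda_\RR$, the class $\sum_i\mathrm{pr}_i^*\omega$ descends to
$V_t$. Let $\omega^{(r)}$ be its pullback to $M_t$.

For a manifold $M$ and $k\ge2$, let $J_kM$ be the bundle of $k$-jets of maps
$(\CC,0)\to M$. Rescaling the parameter defines an action of $\CC^*$. The
quotient $P_kM$ of the set of nonconstant jets is a bundle of weighted
projective spaces. It carries a $\QQ$-line bundle $\mathcal O(1)$. The direct
image of $\mathcal O(m)$ is the vector bundle $E_{k,m}$ of polynomials of
weight $m$ on the fibres of $J_kM$. Resolve the fibre of $P_kM_t$ by blow-ups
which are equivariant for the structure group. This gives a smooth family of
compact K\"ahler manifolds $\cJ_t$, with maps $\pi:\cJ_t\to M_t$. Let $\xi$ be
the pullback to $\cJ_t$ of $c_1(\mathcal O(1))$.

Call a jet in $X_t^r$ {\em good\/} if its base point has trivial stabilizer and
each of its $r$ components has nonzero first derivative. The manifold $\cJ_t$
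is bimeromorphic to $P_k(X_t^r)/G_r$, and the good jets define a Zariski open
subset of it. For an analytic subset $A\subset X_t$, let
$\Sigma(A)\subset\cJ_t$ be the complement of the set of good jets whose base
point has no coordinate in $\Gamma A$. It is a closed analytic subset.

Outside a countable union of proper analytic subsets, a point $o\in B$
satisfies:
\begin{equation}\label{generic}
\text{for every $r$, each rational Hodge class on $X_o^r$ stays Hodge over
$B$.}
\end{equation}
For such $o$ we have $\Pic(X_o^r)=0$, so $X_o^r$ contains no divisor. An
automorphism of $X_o$ fixes all nearby periods and preserves the K\"ahler cone.
So it acts trivially on $\Lambda$, and $\operatorname{Aut}(X_o)=\Gamma$.

\begin{lem}\label{subsets}
If $o$ satisfies \eqref{generic}, then each proper analytic subset of $\cJ_o$
is contained in $\Sigma(A)$ for some proper analytic subset $A\subset X_o$.
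\end{lem}

We deduce this from two Claims. In both, $X_o$ carries a hyperk\"ahler metric
and $X_o^r$ carries the product metric.

\begin{claim}\label{base}
Let $S\subset X_o^r$ be an irreducible analytic subset which surjects onto each
factor and contains a point with trivial stabilizer. Then $S=X_o^r$.
\end{claim}

\begin{proof}
By \eqref{generic}, the class of $S$ stays Hodge along the twistor line, so it
is $SU(2)$-invariant. By Verbitsky's theorems \cite{Ver95,Ver99}, $S$ is then
trianalytic, and its normalization is a compact hyperk\"ahler manifold whose
map to $X_o^r$ is a totally geodesic immersion. Let $\tilde S$ be the universal
cover of the normalization.

Each projection $p_i:\tilde S\to X_o$ is totally geodesic and surjective. Hence
$dp_i$ is parallel and surjective, and $(\ker dp_i)^\perp$ is tangent to a
factor $S_i$ of $\tilde S$. The map $p_i$ factors through a covering
$S_i\to X_o$, which is an isomorphism because $X_o$ is simply connected. So
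$S_i$ is an irreducible nonflat de Rham factor. If $S_i=S_j$ with $i\ne j$,
then $p_j=\gamma p_i$ for some $\gamma\in\operatorname{Aut}(X_o)=\Gamma$, and
every point of $S$ has nontrivial stabilizer. Thus the factors $S_i$ are
distinct, and $(p_1,\dots,p_r)$ is surjective.
\end{proof}

\begin{claim}\label{fibre}
Let $Z\subset P_k(X_o^r)$ be an irreducible analytic subset which surjects onto
$X_o^r$ and contains the class of a good jet $z$. Then $Z=P_k(X_o^r)$.
\end{claim}

\begin{proof}
Call a vector bundle on $X_o^r$ {\em basic\/} if it is associated with an
irreducible representation of $\Sp(2n,\CC)^r$. A sum of basic bundles is
Hermite--Einstein of degree zero. Its saturated subsheaves have degree zero
because $\Pic(X_o^r)=0$, so they are parallel subbundles. The holonomy group is
Zariski dense in $\Sp(2n,\CC)^r$. Hence these subsheaves come from
subrepresentations.

Let $\mathcal C$ be the category of vector bundles which have a filtration by
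subbundles with basic quotients. We show by induction on the rank that a
saturated subsheaf $F$ of an object $E$ is a subbundle, and that $F$ and $E/F$
lie in $\mathcal C$. Let $E_1$ be the first step of the filtration. Then
$F\cap E_1$ is $E_1$ or $0$. In the first case we pass to $E/E_1$. In the
second case $F$ injects into $E/E_1$, and the induction hypothesis applies to
its saturation $F'$. Both $F$ and $F'$ are reflexive. The map $F\to F'$ is an
isomorphism in codimension one, as there are no divisors. So it is an
isomorphism, and the assertion follows.

In the same way, the image of a morphism in $\mathcal C$ is locally free and
equal to its saturation. Thus $\mathcal C$ is an abelian category in which all
morphisms have constant rank. It is stable under tensor products and duals. Let
$x$ be the base point of $z$. Taking the fibre at $x$ makes $\mathcal C$ a
neutral Tannakian category. Let $\Pi$ be its group.

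Let $\mathbf G$ be the group of $k$-jets of symplectic automorphisms of
$(\CC^{2n},0)$. We have $\mathbf G=\mathbf U\rtimes\Sp(2n,\CC)$ with
$\mathbf U$ unipotent. The Lie algebra of $\mathbf U$ is
$\mathsf S^3\oplus\dots\oplus\mathsf S^{k+1}$, where $\mathsf S^i$ is the
irreducible representation on Hamiltonians of degree $i$. Since
$\{\mathsf S^3,\mathsf S^i\}=\mathsf S^{i+1}$, the abelianization of
$\mathbf U$ is $\mathsf S^3$. The $k$-jets of Darboux charts of the factors
form a principal $\mathbf G^r$-bundle on $X_o^r$. Its associated vector bundles
lie in $\mathcal C$. So a choice of charts at $x$ gives a homomorphism
$\Pi\to\mathbf G^r$. Let $\mathbf H$ be the image.

We show that $\mathbf H=\mathbf G^r$. By the first paragraph, $\mathbf H$ and
$\Sp(2n,\CC)^r$ have the same invariant subspaces in every representation of
the latter group. By Chevalley's theorem, $\mathbf H$ surjects onto
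$\Sp(2n,\CC)^r$. The image of $\mathbf H\cap\mathbf U^r$ in $(\mathsf S^3)^r$
is therefore a subrepresentation. The $r$ summands are pairwise nonisomorphic,
so this image is the sum of some of them.

Suppose that the $i$-th summand is missing. Then $\mathbf H$ acts through a
reductive quotient on $2$-jets of functions on the $i$-th factor. So the
pullback by $\mathrm{pr}_i$ of the sequence
$$
0\to \operatorname{Sym}^2\Omega^1_{X_o}\to I_\Delta/I_\Delta^3\to
\Omega^1_{X_o}\to0
$$
splits, where $I_\Delta$ is the ideal of the diagonal of $X_o$. Restricting to
a slice, we get a holomorphic connection on the tangent bundle of $X_o$. This
contradicts $c_2(X_o)\neq0$ in $H^4(X_o,\CC)$. Hence
$\mathbf H\cap\mathbf U^r$ surjects onto the abelianization of $\mathbf U^r$.
As $\mathbf U^r$ is nilpotent, $\mathbf H=\mathbf G^r$.

The orbit $\mathbf G^rz$ is dense in the fibre of $J_k(X_o^r)$ over $x$.
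Indeed, a germ of an immersed curve in a symplectic manifold is an integral
curve of some Hamiltonian. Completing this Hamiltonian to Darboux coordinates
turns the curve into a coordinate axis with its standard parameter.

Suppose now that $Z\ne P_k(X_o^r)$. For some $m$, the coherent subsheaf
$I\subset E_{k,m}$ of polynomials vanishing on $Z$ is nonzero. It is saturated,
since $Z$ is irreducible and surjects onto $X_o^r$. So it is a subobject in
$\mathcal C$. Its fibre at $x$ is a nonzero $\mathbf G^r$-invariant space of
polynomials which vanish at $z$. They vanish on a dense orbit, which is absurd.
\end{proof}

\begin{proof}[Proof of Lemma \ref{subsets}]
Components without good jets lie in $\Sigma(\emptyset)$. The other components
give finitely many proper irreducible analytic subsets $Z\subset P_k(X_o^r)$,
each containing a good jet. By Claims \ref{base} and \ref{fibre}, each $Z$
projects onto a proper analytic subset of one of the factors. Let $A$ be the
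union of these subsets.
\end{proof}

Next we carry this information over to nearby fibres.

\begin{lem}\label{spread}
For almost every $o\in B$ the following holds for all $r$ and $k$. Let $a$ be a
big class on $\cJ_o$. If $t$ is close to $o$ and $a'$ is a real $(1,1)$-class
on $\cJ_t$ close to $a$, then there is a proper analytic subset
$A\subset X_t$ such that $a'$ is nonnegative on every irreducible curve not
contained in $\Sigma(A)$.
\end{lem}

\begin{proof}
Consider the triples $(t,Z,A)$, where $Z\subset\cJ_t$ and $A\subsetneq X_t$ are
closed complex subspaces and $Z\subset\Sigma(A)$ as sets. The last condition
says that some power of the ideal of $\Sigma(A)$ vanishes on $Z$. So the
triples form a countable union of analytic subspaces of relative Douady spaces.
These spaces have countable topology \cite{Fuj}.

By principalization of ideals, generic smoothness and induction on the
dimension, we can cover the set of triples by countably many manifolds $T$ with
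the following property. Over $T$ there is a sequence of blow-ups, with centres
lying over $Z$ and smooth over $T$, which turns $Z$ into a divisor whose
components are smooth over $T$. We do this for all $r$ and $k$. By Sard's
theorem, almost every $o$ satisfies \eqref{generic} and is a regular value of
all the maps $T\to B$. Fix such an $o$.

By Demailly's regularization theorem \cite{Dem92}, the class $a$ contains a
K\"ahler current with analytic singularities along a proper subspace
$Z_o\subset\cJ_o$. Lemma \ref{subsets} gives a triple $(o,Z_o,A_o)$. It lies on
some $T$, and $T\to B$ has a local section through it. We obtain triples
$(t,Z_t,A_t)$ for $t$ near $o$ and a smooth family of modifications
$\mu_t:\cJ'_t\to\cJ_t$.

Since $\mu_o$ principalizes $Z_o$, there is an effective $\RR$-divisor $D_o$
supported over $Z_o$ such that $\mu_o^*a-[D_o]$ is K\"ahler. It extends to
effective divisors $D_t$ supported over $Z_t$. The class $\mu_t^*a'-[D_t]$ is
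of type $(1,1)$, so it is K\"ahler when $(t,a')$ is close to $(o,a)$. Hence
$a'$ is nonnegative on curves not contained in $Z_t$, and
$Z_t\subset\Sigma(A_t)$.
\end{proof}

The big class will come from the following theorem. Put
$c_k=\frac1{kN}\bigl(1+\frac12+\dots+\frac1k\bigr)$.

\begin{thm}[Demailly \cite{Dem11}]\label{demailly}
Given $N$, $R$ and a rational $\eta>0$, there is $k\ge2$ with the following
property. Let $(M,\theta)$ be a compact K\"ahler manifold of dimension $N$.
Assume that $[\theta]$ is rational and that the curvature tensor has norm at
most $R$. Then the sum of $c_1(\mathcal O(1))$ and the pullback of
$c_k(\eta[\theta]-K_M)$ is the class of an effective $\QQ$-divisor on $P_kM$.
\end{thm}

This is the lower bound for $h^0$ in the main theorem of \cite{Dem11}, applied
to the twist $F=\eta[\theta]-K_M$. We give $F$ the metric for which $K_M+F$ has
curvature $\eta\theta$. The lower bound is then a positive multiple of
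$(\eta^N-O(1/\log k))\int_M\theta^N$. The error is estimated there pointwise in
terms of the curvature, so $k$ depends only on $N$, $R$ and $\eta$.

We can now prove Proposition \ref{gonal}. Take $o$ as in Lemma \ref{spread}.
Fix $r\le d$ and a rational number $\eta$ with $0<2d\eta\le\varepsilon$.

\medskip\noindent
{\bfseries Step 1.\quad} We construct a big class on $\cJ_o$. Choose an
effective exceptional $\QQ$-divisor $E$ such that $\omega^{(r)}-[E]$ is
K\"ahler on $M_o$, and extend $E$ to nearby fibres. Write
$\theta(\omega')=\omega'^{(r)}-[E]$.

By \eqref{approx} there are $(t_j,\omega_j)\to(o,\omega)$ in $\cK$ with
$\omega_j$ rational. The classes $\theta(\omega_j)$ contain K\"ahler forms with
uniformly bounded curvature. By Theorem \ref{demailly} there is one $k$ such
that
$$
\alpha(\omega_j):=\xi+c_k\,\pi^*\bigl(\eta\,\theta(\omega_j)-K_M\bigr)
$$
is effective on $\cJ_{t_j}$ for all large $j$. So $\alpha(\omega)$ is
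pseudoeffective on $\cJ_o$.

The class $\xi$ is the sum of a $\pi$-ample class and an effective class. Hence
$\xi+b\,\pi^*\theta(\omega)$ is big for some $b>0$. Put $\delta=c_k\eta/b$ and
$$
a(\omega'):=\alpha(\omega')+\delta\bigl(\xi+b\,\pi^*\theta(\omega')\bigr)
=(1+\delta)\xi+c_k\,\pi^*\bigl(2\eta\,\theta(\omega')-K_M\bigr).
$$
Then $a(\omega)$ is big. Choose $U$ so that Lemma \ref{spread} applies to
$a(\omega')$ for all $(t,\omega')\in U$ and all $r\le d$. Given
$(t,\omega')\in U$, let $A\subset X_t$ be a proper $\Gamma$-invariant analytic
subset which contains the $d$ subsets so obtained and the fixed loci of the
nontrivial elements of $\Gamma$.

\medskip\noindent
{\bfseries Step 2.\quad} We attach a rational curve in $M_t$ to $f:C\to X_t$.
Choose $\varphi:C\to\PP^1$ of degree $e\le d$. Let $\nu:Y\to C$ be its Galois
closure, with group $G$ over $\PP^1$. There are at most $e$ distinct maps
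$f\nu g:Y\to X_t$ with $g\in G$. Among them choose representatives
$f_1,\dots,f_r$ modulo composition with $\Gamma$, and put
$F=(f_1,\dots,f_r):Y\to X_t^r$.

No relation $f_i=\gamma f_j$ holds with $i\ne j$, and $f(C)\not\subset A$. So a
general point of $F(Y)$ has trivial stabilizer. For each $g\in G$ there is
therefore a unique $\rho(g)\in G_r$ with $Fg=\rho(g)F$. If $\rho(g)=1$, then
$g$ fixes all the maps $f\nu g'$. Since $f$ is birational onto its image and
$Y$ is the Galois closure, this forces $g=1$.

The map $F$ descends to $\PP^1\to V_t$, and this lifts to $\ell:\PP^1\to M_t$.
If $g\ne1$ fixes $y\in Y$, then $\rho(g)\ne1$ fixes $F(y)$. So $\ell$ sends
each branch point of $\varphi$ into the support of $K_{M_t}$, by
\eqref{terminal}. The curve $\ell(\PP^1)$ is not contained in that support. The
Riemann--Hurwitz formula now gives
\begin{equation}\label{branch}
2g(C)-2\le d\,(K_{M_t}\cdot\ell).
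\end{equation}
We also have
\begin{equation}\label{degree}
\theta(\omega')\cdot\ell\le\omega'^{(r)}\cdot\ell
=\frac1{|G|}\sum_{i=1}^r\deg f_i^*\omega'
=\frac re\deg f^*\omega'\le\deg f^*\omega'.
\end{equation}

\medskip\noindent
{\bfseries Step 3.\quad} We bound $K_{M_t}\cdot\ell$. Take a nonzero
holomorphic vector field on $\PP^1$. The $k$-jets of $\ell$ along its flow
define a holomorphic map $\PP^1\to J_kM_t$, and hence a lift
$\tilde\ell:\PP^1\to\cJ_t$. For sufficiently divisible $m$, evaluation of
polynomials on these jets is a nonzero homomorphism
$\tilde\ell^*\mathcal O(m)\to\mathcal O_{\PP^1}$. Thus
$\xi\cdot\tilde\ell\le0$.

Each $f_i$ is nonconstant with image $f(C)\not\subset A$. So $\tilde\ell$ does
not map into $\Sigma(A)$, and $a(\omega')\cdot\tilde\ell\ge0$ by Step 1. It
follows that
$$
K_{M_t}\cdot\ell\le2\eta\,\theta(\omega')\cdot\ell .
$$
With \eqref{branch} and \eqref{degree}, this proves Proposition \ref{gonal}.
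\end{proof}

\begin{prop}\label{genus}
Let $(t_j,\omega_j)\to(o,\omega)$ in $\cK$. Assume that
$\Pic(X_{t_j})=\ZZ h_j$ and $\omega_j=h_j/s_j$ with $s_j\to\infty$. There is
$c>0$ such that, for each $e_0\ge0$, the following holds for all large $j$. Let
$p:X'\to X_{t_j}$ be a birational morphism from a projective manifold, and let
$L\ne0$ be a base point free effective divisor on $X'$. Let $C\to X'$ be a
nonconstant map from a smooth projective curve whose image contains a very
general point. If $L\cdot C\le e_0$, then
$$
2g(C)-2\ge c\,(p^*\omega_j\cdot C).
$$
\end{prop}

\begin{proof}
The classes $\omega_j$ contain converging K\"ahler forms. Lelong's inequalitytherefore gives $\lambda,v>0$, independent of $j$, with two properties. An
effective divisor of class $s\omega_j$ has multiplicity at most $\lambda s$ at
every point. Every curve in $X_{t_j}$ has $\omega_j$-degree at least $v$.

Take $L$ general in its linear system and put $D=p_*L$. Then $[D]=s\omega_j$
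with $s\ge s_j$. Write
$$
p^*D=L+\sum m_iE_i,\qquad K_{X'}=\sum a_iE_i,
$$
where the $E_i$ are the exceptional divisors and $a_i\ge1$. The log canonical
threshold of a divisor on a manifold is at least the inverse of its largest
multiplicity. Hence $m_i\le\lambda s(a_i+1)\le2\lambda sa_i$.

Since $C$ passes through a very general point, it moves in a covering family.
So $E_i\cdot C\ge0$, and the normal sheaf of $C$ is generically generated by
sections. The latter gives $K_{X'}\cdot C\le2g(C)-2$. Therefore
$$
p^*\omega_j\cdot C\le e_0/s_j+2\lambda\,(2g(C)-2).
$$
For large $j$ we have $e_0/s_j\le v/2$, so we can take $c=1/(4\lambda)$.
\end{proof}

For the last Proposition we use primitive symplectic varieties in the sense of
\cite{BL}. Such a variety $W$ has a quadratic form $q_W$ and a Fujiki constant
$c_W$, with $\alpha^{\dim W}=c_Wq_W(\alpha)^{\dim W/2}$.

\begin{prop}\label{bounded}
There is an integer $m=m(n)$ with the following property. Let $W$ be a
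projective primitive symplectic variety of dimension $2n$ with $\QQ$-factorial
terminal singularities and $b_2(W)\ge5$. If a line bundle $H$ on $W$ satisfies
$q_W(H)>0$, then
$$
\irr(W)\le m^{2n}c_W\,q_W(H)^n .
$$
\end{prop}

\begin{proof}
Reflections in prime exceptional divisors are integral Hodge isometries. The
group which they generate moves each integral $(1,1)$-class in the positive
cone into the closed movable cone. See \cite[\S6]{Mar} for smooth $W$ and
\cite{LMP} in general. So we may assume that $H$ is big and lies in the closed
movable cone.

By \cite{BCHM}, a sequence of flops makes $H$ nef and big. Flops do not change
$q_W$ or $c_W$ \cite{BL}, so afterwards $H^{2n}=c_Wq_W(H)^n$. By Birkar's
theorem \cite[Corollary 1.4]{Bir23}, there is $m=m(n)$ such that $|mH|$ is
birational for every nef and big integral divisor $H$ on a klt Calabi--Yau
variety of dimension $2n$. The image has degree at most $(mH)^{2n}$, and we
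compose with a general linear projection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Suppose that the assertion fails. Passing to a subsequence, we may assume that
$\fibgon(X_j)\le d$ for all $j$, or that $u(X_j)\le d$ for all $j$. We may also
assume that the numbers $q(h_j)$ are distinct. Fix $o$ as in Proposition
\ref{gonal} and a K\"ahler class $\omega$ on $X_o$ with $q(\omega)=1$.

\medskip\noindent
{\bfseries Step 1.\quad} We move the $X_j$ close to $X_o$. Mark each $X_j$ so
that it lies in the connected component $\mathfrak M$ of the marked moduli
space which contains $B$. The stabilizer of $\mathfrak M$ in $O(\Lambda)$ has
finite index \cite{Ver13,BL}. So it meets $\mathsf G=SO(\Lambda_\RR)^0$ in a
lattice $\Delta$. Let $\mathsf H\cong SO(2,b_2-3)^0$ be the identity component
of the stabilizer of $\omega$. It is semisimple without compact factors, and it
is a maximal connected subgroup of the simple group $\mathsf G$.

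Write $h_j/s_j=g_j\omega$, where $s_j=\sqrt{q(h_j)}$ and $g_j\in\mathsf G$. The
orbits $\Delta g_j\mathsf H$ in $\Delta\backslash\mathsf G$ are closed and have
finite volume, because the $h_j$ are rational. They are pairwise distinct,
because the $h_j$ are primitive with distinct squares. For a pair
$\mathsf H\subset\mathsf G$ as above, every sequence of distinct
$\mathsf H$-orbits of finite volume becomes equidistributed. This is the
theorem of Mozes and Shah \cite{MS}, combined with the nondivergence theorem of
Dani and Margulis; see also \cite[\S1]{BQ}. Hence there are
$\gamma_j\in\Delta$ with $\gamma_jh_j/s_j\to\omega$. Changing the markings, we
may assume that $\omega_j:=h_j/s_j$ tends to $\omega$.

By \eqref{approx} there are $t_j\to o$ such that $h_j$ is ample on $X_{t_j}$.
The locus of $\mathfrak M$ where $h_j$ is ample is connected
\cite[Corollary 7.4]{Mar}. So $(X_{t_j},h_j)$ is a polarized deformation of
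$(X_j,h_j)$. Take $t_j$ very general in the hypersurface of $B$ where $h_j$ is
of type $(1,1)$. We may then replace $X_j$ by $X_{t_j}$, and
$\Pic(X_j)=\ZZ h_j$.

\medskip\noindent
{\bfseries Step 2.\quad} We find $X'$, $L$ and $C$ as in Proposition
\ref{genus}, with $e_0$ independent of $j$. The curve $C$ will have gonality at
most $d$, will be birational onto its image, and will pass through any
prescribed very general point.

If $\fibgon(X_j)\le d$, resolve a fibration by such curves to a morphism
$X'\to T$. Let $C$ be a very general fibre, and let $L$ be the pullback of a
very ample divisor on $T$. Then $L\cdot C=0$.

If $u(X_j)\le d$, then by \cite{BCHM} there is a generically finite morphism
$X'\to P$ of degree at most $d$, where $P\to T$ is a Mori fibre space with
terminal singularities. By \cite{MM}, the fibres of $P\to T$ are covered by
rational curves of anticanonical degree at most $4n$. Take one through the
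image of the prescribed point. Let $C$ be the normalization of a component of
its preimage through that point. If $\dim T>0$, we pull $L$ back from $T$ as
before. If $T$ is a point, then $P$ is a terminal Fano variety. These are
bounded \cite{Bir21}, so $-m_0K_P$ is very ample for some $m_0=m_0(n)$. Its
pullback $L$ satisfies $L\cdot C\le4nm_0d$.

\medskip\noindent
{\bfseries Step 3.\quad} Let $c$ be the constant of Proposition \ref{genus}.
Apply Proposition \ref{gonal} with $\varepsilon=c/2$. For large $j$ we have
$(t_j,\omega_j)\in U$, and we can choose $f:C\to X_j$ as in Step 2 with
$f(C)\not\subset A$. Then
$$
c\deg f^*\omega_j\le2g(C)-2\le\frac c2\deg f^*\omega_j .
$$
This is impossible, since $\deg f^*\omega_j>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Let $\gamma\in\Gamma$ have a fixed component of codimension two. Replacing it
by a power, we may assume that its order is a prime $p$. Its fixed components
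are smooth and disjoint. Along those of codimension two,
$X_t/\langle\gamma\rangle$ has transversal $A_{p-1}$ singularities. Resolve
these minimally. We obtain a locally trivial family $W_t$ of primitive
symplectic varieties with terminal quotient singularities, and $W_t$ is
projective whenever $X_t$ is.

We have $\Lambda_\QQ\subset H^2(W_t,\QQ)$. By the Fujiki relation, $q_W$
restricts to a positive multiple of $q$. Let $E$ be a nonzero effective
exceptional Cartier divisor. Then $E\cdot\alpha^{2n-1}=0$ for all
$\alpha\in\Lambda$, so $E$ is orthogonal to $\Lambda$. Both $q$ and $q_W$ are
nondegenerate with three positive directions, so $q_W(E)<0$.

By Meyer's theorem, $\Lambda_\QQ\oplus\QQ E$ has a nonzero isotropic vector.
Hence its rational isotropic lines are dense among the real ones. So there is
an isotropic vector $w-yE$, with $w\in\Lambda$ and $y\in\ZZ$, such that the ray
of $w$ is as close as we like to the ray of a K\"ahler class of $X$. Choose
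$v\in\Lambda$ with $q(v)>0$ and $q(v,w)=0$. After scaling, $v$ and $w$ are
integral on $W_t$. Put
$$
\tilde h_j=v+jw,\qquad H_j=v+j(w-yE).
$$
Then $q(\tilde h_j)\to\infty$, whereas $q_W(H_j)=q_W(v)>0$ for all $j$.

Since $w\wedge\tilde h_j=w\wedge v\neq0$, the class $\tilde h_j$ is a bounded
positive multiple of a primitive class $h_j$. Thus $q(h_j)\to\infty$. By
\eqref{approx}, for large $j$ the class $h_j$ is ample on $X_t$ for all $t$ in
a nonempty open subset of a hypersurface of $B$. For such $t$, the class $H_j$
is that of a line bundle on $W_t$. Proposition \ref{bounded} gives
$$
\irr(X_t)\le p\,\irr(W_t)\le p\,m^{2n}c_W\,q_W(v)^n .
$$
The right hand side does not depend on $j$. Taking $t$ very general gives the
required sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{known}]
All these deformation types have $b_2\ge7$. The group $\Gamma$ is trivial for
the types $K3^{[n]}$ \cite{Bea} and $\mathrm{OG}10$ \cite{MW}. For
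$\mathrm{OG}6$ it is $(\ZZ/2)^8$, and the fixed loci of its nontrivial elements
consist of $K3$ surfaces or isolated points \cite{MW}. In these cases Theorem
\ref{main} (1) applies.

Let $K_n(S)\subset S^{[n+1]}$ be the generalized Kummer variety of an abelian
surface $S$. Its group $\Gamma$ is $S[n+1]\rtimes\{\pm1\}$, acting through $S$
\cite{BNS}. Let $F$ be a fixed component of an element $\gamma\ne1$. At a
general point of $F$, the restriction of the symplectic form is pulled back
from a stratum of the symmetric product. This restriction is nondegenerate, so
the Hilbert--Chow morphism is generically finite on $F$. A $\gamma$-invariant
cycle is a sum of orbits, and $\gamma$ has finitely many fixed points on $S$.
Hence
$$
\dim F\le2\lfloor(n+1)/2\rfloor .
$$
For $n\ge4$ this is less than $2n-2$, and Theorem \ref{main} (1) applies. For
$n=2$ and $n=3$, the subschemes $\{0,x,-x\}$ and $\{x,-x,x',-x'\}$ give fixed
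components of $-1$ of codimension two. So Theorem \ref{main} (2) applies.

Finally, let $K$ be any projective manifold of type $\mathrm{Kum}^3$. By
Floccari's theorem \cite{Flo}, the quotient of $K$ by a subgroup
$(\ZZ/2)^5\subset\Gamma(K)$ has a resolution $W$ of type $K3^{[3]}$. The
rational transcendental Hodge structure of $W$ embeds in that of $K$, so it has
rank at most $6$. Therefore the even hyperbolic lattice $\Pic(W)$ has rank at
least $17$. It embeds primitively in the unimodular Mukai lattice of rank $24$,
so its discriminant group is generated by at most $7$ elements. By
\cite[Corollary 1.13.5]{Nik} it contains a hyperbolic plane, and hence a class
of square $2$. Proposition \ref{bounded} gives
$$
\irr(K)\le32\,\irr(W)\le256\,m(3)^6c_W ,
$$
where $c_W$ is the Fujiki constant of the type $K3^{[3]}$.
\end{proof}

\end{document}
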